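\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Counting flat planar maps with a boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count by perimeter the quadrangulations with a boundary whose internal vertices all have degree $4$. When the boundary angles are smaller than $2\pi$, these maps are the self-overlapping polygons of the square lattice. They contain the self-avoiding polygons, and their enumeration was posed by Ferrari as the lattice version of flat Jackiw--Teitelboim gravity. We determine their generating function, with a weight on corners. We deduce that the number of polygons of perimeter $n$ is asymptotic to $C\mu^n/(n^3\log^2n)$, where $\mu=2.7227\ldots$ is given by an elementary equation, and that their mean area is asymptotic to an explicit multiple of $n\log^2n$.

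For unrestricted boundary angles we obtain a closed formula, both for quadrangulations and for triangulations with internal degree $6$. The growth rate is then that of the spanning trees of the underlying lattice.
\end{abstract}

\maketitle

\section{Introduction}
This article is about planar maps with a boundary in which the degrees of both the faces and the vertices are prescribed. A \emph{map with a boundary} is a planar map with a distinguished face whose contour, the \emph{boundary}, is a simple cycle. The length of the boundary is the \emph{perimeter}. The other faces, and the vertices and edges off the boundary, are \emph{internal}. The map is \emph{rooted} if a boundary edge is marked. It is a \emph{quadrangulation} (resp.\ \emph{triangulation}) if its internal faces have degree $4$ (resp.\ $3$). Bernardi and Fusy~\cite{BF} gave bijections counting these maps, with any number of boundaries; the formula for triangulations is due to Krikun~\cite{Kri}. Such results control the degrees of the faces but leave the degrees of the vertices free.

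We call a quadrangulation (resp.\ triangulation) with a boundary \emph{flat} if all its internal vertices have degree $q=4$ (resp.\ $q=6$). A flat map can be laid out on the square (resp.\ triangular) lattice, possibly overlapping itself. A \emph{frame} is a choice of such a layout, up to translation. The \emph{angle} of a boundary vertex is its number of corners in internal faces. A \emph{self-overlapping polygon}, or \emph{polygon} for short, is a framed flat quadrangulation whose angles are all at most $3$. This means that the layout is locally injective, including along the boundary. The polygons whose layout is injective are the self-avoiding polygons. Vertices of angle $1$ and $3$ are called \emph{convex} and \emph{reflex}. The \emph{area} is the number of internal faces.

We now state the results. Let $F(x,y,\om)$ be the generating function of polygons, where $x$ counts horizontal boundary edges, $y$ counts vertical boundary edges, and $\om$ counts reflex vertices. Thus $F(x,x,\om)=x^4+2x^6+(3+4\om)x^8+\cdots$.

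\begin{theo}\label{theo:exact}
There are unique power series $a,b,b',d$ in $x,y$ such that the Laurent polynomial
\begin{equation}\label{eq:P}
P(z,w)=a-b\,(z+z^{-1})-b'(w+w^{-1})-d\,(z+z^{-1})(w+w^{-1})
\end{equation}
equals $1$ at $x=y=0$ and satisfies
\begin{equation}\label{eq:cond}
[z^0w^0]\log P=0,\quad [z^1w^0]\log P=-x,\quad [z^0w^1]\log P=-y,\quad [z^1w^1]\log P=-\om xy.
\end{equation}
The generating function of self-overlapping polygons is given by
\begin{equation}\label{eq:F}
\om^4x^2y^2\,F=(1+x^2)(1+y^2)+2\om(\om-2)x^2y^2-a.
\end{equation}
\end{theo}

The growth rate is expressed in terms of two elementary functions, which are analytic for $k>-1$:
\begin{equation}\label{eq:XY}
X(k)=\frac{k+1}{k-1}\left(1-\frac4\pi\,\frac{\arctan\sqrt k}{\sqrt k}\right),\qquad
Y(k)=\frac{2}{k-1}\left(X(k)-1+\frac2\pi\right).
\end{equation}

\begin{theo}\label{theo:asympt}
Let $\om>0$. The equation $Y(k)=\om X(k)^2$ has a unique solution $k>-1$. At this solution set
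$$\mu=\frac1{X(k)},\qquad \tau=\frac{2\om X(k)X'(k)-Y'(k)}{X'(k)-Y'(k)}>0.$$
There is a constant $C>0$, given in Section~\ref{sec:polyasympt}, such that as $n\to\infty$ through even integers,
$$[x^n]F(x,x,\om)\sim C\,\frac{\mu^n}{n^3\log^2n}.$$
Moreover, a random polygon of perimeter $n$, chosen with weight $\om$ per reflex vertex, has expected area
$$\mathbb E[\mathrm{area}]\sim\frac{\mu}{8\pi^2\tau}\;n\log^2n.$$
\end{theo}

For uniform polygons ($\om=1$) one finds $k\approx1.0577$, $\mu\approx2.7228$, and a mean area of about $0.0423\,n\log^2n$. For comparison, the growth rate of self-avoiding polygons is not known exactly, and is estimated at $2.638$; see~\cite{Gut}.

When the angles are unrestricted the answer is simpler. Let
$$A_4=z+z^{-1}+w+w^{-1},\qquad A_6=A_4+zw+(zw)^{-1}.$$
Then $W_j:=[z^0w^0]A_q^{\,j}$ is the number of closed walks of length $j$ from the origin of the lattice of degree $q$. We write $\av{\cdot}$ for the average over the torus $|z|=|w|=1$.

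\begin{theo}\label{theo:free}
Let $q\in\{4,6\}$ and $n\ge3$. The number of rooted flat maps of perimeter $n$ with internal vertices of degree $q$ is
\begin{equation}\label{eq:rn}
r_n=-\frac{n}{q\,(n-1)^2}\;[t^n]\exp\Big(-(n-1)\sum_{j\ge1}W_j\frac{t^j}{j}\Big).
\end{equation}
Let $\mu_q=\exp\av{\log(q-A_q)}$. Then $r_n\sim C_q\,\mu_q^{\,n-1}/(n^2\log^2n)$, where $C_4=2\pi$ (for $n$ even) and $C_6=2\pi/\sqrt3$.
\end{theo}

For $q=4$ we have $W_{2j}=\binom{2j}{j}^2$, and \eqref{eq:rn} gives $1,3,14,80$ for $n=4,6,8,10$. For $q=6$ it gives $1,2,5,15$ for $n=3,4,5,6$. The constants $\mu_4=e^{4G/\pi}\approx3.2099$, where $G$ is Catalan's constant, and $\mu_6\approx5.0295$ are the growth rates per vertex of the spanning trees of the two lattices~\cite{Wu}.

Let us discuss earlier work. Self-overlapping curves are a classical subject in topology and computational geometry~\cite{SVW}. Two different polygons may have the same boundary walk; we count the surfaces. The problem of counting them by perimeter was put forward by Ferrari~\cite{Fe1,Fe2} as a microscopic definition of Jackiw--Teitelboim gravity in zero curvature. His non-rigorous arguments predict a boundary of dimension $2$, which agrees with the area in Theorem~\ref{theo:asympt} up to logarithms. The closest rigorous result is due to Budd~\cite{Bu}. He counted \emph{rigid quadrangulations}, which are the combinatorial types of generic rectilinear flat discs, by their number of corners. His proof is a bijection with labeled maps that had been counted by Bousquet-M\'elou and Elvey Price~\cite{BMEP}, and a factor $\log^{-2}n$ already appears there. To our knowledge, no exact or asymptotic count by perimeter was known. Almost flat maps \emph{without} boundary behave differently: they were studied by matrix integrals in~\cite{KSW} and by modular forms in~\cite{EGS}.

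Our strategy is to cut a flat map into horizontal rows, as Temperley did for directed classes of polygons~\cite{Te}. Here the rows form a tree, and the resulting functional equations are not linear. To solve them we exhibit expressions that are symmetric under $z\mapsto1/z$ and of degree at most $1$ in $z$, hence are Laurent polynomials. This step is in the spirit of Tutte's method of invariants (see~\cite{BBMR}).

The plan is the following. Section~\ref{sec:rows} describes the decomposition into rows. Section~\ref{sec:free} treats the simpler case of unrestricted angles, and Section~\ref{sec:poly} treats polygons. Section~\ref{sec:asympt} derives the asymptotic results from three analytic lemmas, which are proved in Section~\ref{sec:proofs}. Section~\ref{sec:remarks} gathers some remarks and questions.

\section{Flat maps and their rows}\label{sec:rows}

\subsection{Frames}
We view the internal faces of a flat map $M$ as unit squares or unit equilateral triangles. The interior of $M$ is then a simply connected flat surface. So there is an orientation-preserving map from $M$ to the plane, locally isometric in the interior, which sends faces onto tiles of the lattice. This is the \emph{layout}. It is unique up to translation and rotation. We draw the lattice so that one family of edges is horizontal.

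A framed map has no nontrivial automorphism. Indeed, an automorphism translates a bounded layout, so it preserves the layout. It also has finite order, so it has an interior fixed point, and the layout is injective near this point. Rooted flat maps can be identified with framed flat maps having a marked horizontal boundary edge with the map lying above it.

\subsection{Rows and seams}
A \emph{row} of a framed flat map is a maximal set of internal faces connected through non-horizontal edges. A \emph{seam} is a maximal path of horizontal internal edges whose vertices, except for the two ends, are internal. A \emph{strip} is a nonempty sequence of consecutive tiles lying between two consecutive horizontal lattice lines. It has a top side, a bottom side, and two non-horizontal end edges.

\begin{lem}\label{lem:rows}
Cutting a framed flat map along its seams gives its rows, and each row is a strip whose end edges are boundary edges. Each side of a row is divided into boundary edges and seams. Each seam lies on the top side of one row and on the bottom side of another, and the rows and seams form a tree.

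Conversely, glue finitely many strips in a tree-like fashion. Suppose that each gluing identifies a segment of a top side with a segment of a bottom side of the same positive length, and that the segments used on any side have disjoint interiors. Then the result is a framed flat map, whose rows and seams are the given strips and segments.
\end{lem}

\begin{proof}
Each face has two non-horizontal edges, a left one and a right one. Crossing the right one moves the layout strictly to the right. Hence a row is a finite strip ending with boundary edges.

An internal vertex has exactly one horizontal edge in each direction. Hence a seam is a straight path with both ends on the boundary. The faces just above it lie in one row, and so do the faces just below it. The seams are chords of a disc with disjoint interiors, so they cut it into discs arranged as a tree. These pieces are the rows, because every horizontal internal edge belongs to a seam.

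For the converse, glue along one segment at a time. Gluing two discs along a boundary arc gives a disc with a simple boundary. The ends of the arc stay on the boundary, and its other vertices become internal vertices of degree $q$.
\end{proof}

Both ends of a side of a row are on the boundary. If the side has length $\ell$, each of the two boundary paths between these ends has at least $\ell$ edges (at least $\ell$ horizontal edges if $q=4$). Moreover, a map of perimeter $n$ has at most $n/2$ rows. So there are finitely many flat maps of each perimeter.

Below, a variable $z$ records the length of a side or of a part of a side. By the preceding bound, all our series are power series in $x$ (and $y$) whose coefficients are Laurent polynomials in $z$. For such a series $H$ we write $\bar H(z)=H(1/z)$. We denote by $[H]_{>0}$ and $[H]_{\le0}$ its parts with positive and nonpositive powers of $z$, and by $\CT H$ its constant term (in $z$, or in $z$ and $w$). We say that $H$ has \emph{degree at most $1$} if it contains no power $z^j$ with $j\ge2$. We will use the following observation:
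\begin{equation}\label{eq:obs}
\text{if $H=\bar H$ has degree at most $1$, then $H=h_0+h_1(z+z^{-1})$ with $h_0,h_1$ independent of $z$.}
\end{equation}

\section{Flat maps with arbitrary angles}\label{sec:free}
In this section we prove~\eqref{eq:rn}. Boundary edges have weight $x$.

Let $u_j$ be the total weight of what can be attached beyond a seam of length $j$, and let $U=\sum_{j\ge1}u_jz^j$. By reflection, it does not matter whether we attach above or below. By Lemma~\ref{lem:rows}, a side of a row is an arbitrary sequence of boundary edges and seams. Its generating function, including everything attached to it, is therefore
$$S=\frac1{1-xz-U}.$$

Consider the row lying above a seam. Its bottom side consists of the seam and of two arbitrary sequences, one on each side of the seam. Its end edges have weight $x^2$. For $q=4$ its top side has the same length as its bottom side. For $q=6$ each end edge has two possible slopes, so that the two lengths differ by $-1,0,0$ or $1$. With $J=1$ for $q=4$ and $J=1+z$ for $q=6$, we get
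$$U=\big[x^2J\bar J\,S\,\bar S^2\big]_{>0}.$$

It follows that $x^2J\bar JS\bar S^2+1/S$ has degree at most $1$, and that its coefficient of $z$ is $-x$. Both properties are preserved when we divide by $\bar S=1+O(1/z)$. Setting $V=S\bar S$ and applying~\eqref{eq:obs}, we find a series $c=c(x)$ such that
\begin{equation}\label{eq:V}
x^2J\bar J\,V+\frac1V=c-x(z+z^{-1}).
\end{equation}
Equivalently,
\begin{equation}\label{eq:factfree}
c-xA_q=\frac1{S\bar S}\,\big(1-xJVw\big)\big(1-x\bar JVw^{-1}\big).
\end{equation}
Taking logarithms gives
\begin{equation}\label{eq:logfree}
\CT\log(c-xA_q)=0,\qquad [z^1w^0]\log(c-xA_q)=-(x+u_1).
\end{equation}

By the symmetry of the lattice, each of the $q$ monomials of $A_q$ has coefficient $-(x+u_1)$ in $\log(c-xA_q)$. Therefore
$$\frac{dc}{dx}=\CT\Big[(c-xA_q)\frac{d}{dx}\log(c-xA_q)\Big]=q\,x\,\frac{d}{dx}(x+u_1).$$
What is attached above a seam of length $1$ is an arbitrary rooted flat map, with unweighted root edge. Thus $xu_1=\sum_nr_nx^n$, and
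\begin{equation}\label{eq:c}
c=1+\frac q2x^2+q\sum_{n\ge3}\frac{n-1}{n}\,r_nx^n.
\end{equation}

Finally, let $t=x/c$ and $g(t)=\sum_{j\ge1}W_jt^j/j$. The first equation of~\eqref{eq:logfree} reads $c=e^{g(t)}$, that is, $t=xe^{-g(t)}$. The Lagrange inversion formula gives, for $n\ge2$,
$$[x^n]c=\frac1n[t^{n-1}]\,g'(t)e^{-(n-1)g(t)}=-\frac1{n-1}[t^n]\,e^{-(n-1)g(t)}.$$
Comparing with~\eqref{eq:c} proves~\eqref{eq:rn}.

\section{Self-overlapping polygons}\label{sec:poly}
In this section we prove Theorem~\ref{theo:exact}. The rows are now rectangles.

\subsection{Functional equations}
We first express the condition on the angles in terms of rows.

\begin{lem}\label{lem:angles}
A framed flat quadrangulation is a polygon if and only if
\begin{itemize}
\item[(i)] any two seams on the same side of a row are separated by at least one boundary edge;
\item[(ii)] each end of each seam is a corner of at least one of the two rows containing this seam.
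\end{itemize}
The reflex vertices are then the ends of seams that are a corner of exactly one of these two rows.
\end{lem}

\begin{proof}
A row contributes $1$ to the angle at each of its corners, and $2$ at the other boundary vertices of its sides. If (i) fails, some angle is at least $1+2+1$. If (ii) fails, some angle is at least $2+2$. If both hold, an end of a seam belongs to exactly two rows and has angle $1+1$ or $1+2$. Any other boundary vertex belongs to a single row.
\end{proof}

These conditions do not couple the top and bottom sides of a row. Let $f_\ell$ be the total weight of the two end edges of a row of length $\ell$, of its top side, and of everything attached to that side. Let $f=\sum_{\ell\ge1}f_\ell z^\ell$. By reflection, the same series describes bottom sides.

Consider a seam on the top side of a row $R$, and the row $R'$ above it. By~(ii), $R'$ can overhang the seam only at an end which is a corner of $R$. Let $O=1+O_1z+\cdots$ be the generating function of a possibly empty overhang. It accounts for the overhanging part of the bottom side of $R'$, for everything attached to this part, and, if the overhang is nonempty, for the reflex vertex where it starts. The generating function of a seam, with all that lies beyond it, is then
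\begin{itemize}
\item $\om^2f$ if the seam reaches no corner of $R$;
\item $\om T$, where $T:=[f\bar O]_{>0}$, if it reaches a given corner of $R$ but not the other;
\item $[f\bar O^2]_{>0}$ if it reaches both corners of $R$.
\end{itemize}
The explicit factors $\om$ account for the ends of the seam that are not corners of $R$.

By (i), the generating function $E$ of a part of a side that begins and ends with a boundary edge satisfies $E=xz+xz(1+\om^2f)E$. Hence
\begin{equation}\label{eq:E}
E=\frac{xz}{\eps},\qquad\text{where }\ \eps:=1-xz(1+\om^2f).
\end{equation}
A nonempty overhang consists of such a part, possibly followed by a seam reaching the corner. A full side is either a single seam, or such a part with an optional seam at each end. Thus
\begin{align}
O&=1+\om E\,(1+\om T),\label{eq:O}\\
f&=y^2\Big([f\bar O^2]_{>0}+E\,(1+\om T)^2\Big).\label{eq:f}
\end{align}

We also need to recover $F$ from these series. Polygons with a marked south-west convex vertex are rows whose bottom side starts with a boundary edge. Their generating function is $\sum_\ell f_\ell\,[z^\ell]E(1+\om T)=\om^{-1}\CT[f\bar O]$. By reflection, the four types of convex vertices give the same series. Since the boundary makes one full turn, a polygon has four more convex vertices than reflex vertices. Therefore
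\begin{equation}\label{eq:corner}
\CT[f\bar O]=\frac\om4\,\big(4F+\om\,\partial_\om F\big).
\end{equation}

\subsection{Solution of the equations}
Let $Z=O+\bar O-1$ and $N=\eps\bar\eps$. Both are symmetric under $z\mapsto1/z$.

\begin{prop}\label{prop:fact}
The series
\begin{equation}\label{eq:fact}
P:=\eps\,\bar\eps\,(1-yZw)(1-yZw^{-1})
\end{equation}
is a Laurent polynomial of the form~\eqref{eq:P}. It satisfies~\eqref{eq:cond}, and
\begin{equation}\label{eq:d}
d=(\om-1)xy-\frac{xy}4\,\partial_\om(\om^4F).
\end{equation}
\end{prop}

\begin{proof}
By~\eqref{eq:E} and~\eqref{eq:O},
\begin{equation}\label{eq:subs}
\om^2xz\,f=1-xz-\eps,\qquad \om xz\,(1+\om T)=\eps\,(O-1).
\end{equation}
Multiply the identity $T=f\bar O-[f\bar O]_{\le0}$ by $\om^2xz$ and use~\eqref{eq:subs}. This gives
\begin{equation}\label{eq:first}
\eps Z=\om xz+(1-xz)\bar O-\om^2xz\,[f\bar O]_{\le0}.
\end{equation}
So $\eps Z$ has degree at most $1$.

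By~\eqref{eq:f}, the series $f(1-y^2\bar O^2)-y^2E(1+\om T)^2$ has no positive power of $z$. Multiplying it by $\om^2xz$ and using~\eqref{eq:subs}, we see that
$$(1-xz-\eps)(1-y^2\bar O^2)-y^2\eps\,(O-1)^2$$
has degree at most $1$. So does $(1-xz)(1-y^2\bar O^2)$. Hence so does their difference
$$\eps\big(1+y^2((O-1)^2-\bar O^2)\big)=\eps\,(1+y^2Z^2)-2y^2\,\eps Z\,\bar O.$$
Since $\eps Z\bar O$ has degree at most $1$, we conclude that $\eps(1+y^2Z^2)$ has degree at most $1$.

Multiplying by $\bar\eps$, we find that the symmetric series $NZ$ and $N(1+y^2Z^2)$ have degree at most $1$. By~\eqref{eq:obs}, the series $P=N(1+y^2Z^2)-yNZ(w+w^{-1})$ has the form~\eqref{eq:P}.

We have $\eps=1-xz+O(z^2)$, $\CT Z=1$ and $[z]Z=\om x$. Taking the logarithm of~\eqref{eq:fact} thus gives~\eqref{eq:cond}. Lastly, by~\eqref{eq:first},
$$d=y\,[z](NZ)=y\,[z](\eps Z)=xy\big(\om-1-\om^2\CT[f\bar O]\big).$$
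Together with~\eqref{eq:corner}, this is~\eqref{eq:d}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:exact}]
At $P=1$, the map sending the four coefficients of $P$ to the corresponding four coefficients of $\log P$ has the identity as Jacobian. So the formal solution of~\eqref{eq:cond} is unique, and it is given by Proposition~\ref{prop:fact}.

Let $\partial$ denote the derivative in any one of $x,y,\om$. By~\eqref{eq:cond},
\begin{equation}\label{eq:envelope}
\partial a=\CT[P\,\partial\log P]=2b\,\partial x+2b'\,\partial y+4d\,\partial(\om xy).
\end{equation}
In particular, by~\eqref{eq:d},
$$\partial_\om a=4xy\,d=4(\om-1)x^2y^2-x^2y^2\,\partial_\om(\om^4F).$$
For $\om=0$ we have $Z=1$ and $\eps=1-xz$, so that $a=(1+x^2)(1+y^2)$. Integrating in $\om$ gives~\eqref{eq:F}.
\end{proof}

\subsection{The area}
Let $F^\bullet$ be the generating function of polygons with a marked internal face. Decomposing at the row of this face gives $F^\bullet=y^{-2}\sum_\ell\ell f_\ell^2$. Write $\eps=\sum_j\eps_jz^j$, so that $\eps_0=1$ and $\eps_{\ell+1}=-\om^2xf_\ell$ for $\ell\ge1$. Then
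$$\om^4x^2y^2F^\bullet=1+\sum_{j\ge0}(j-1)\eps_j^2.$$
Now $\sum_j\eps_j^2=\CT N$ and $\sum_jj\eps_j^2=\CT[N\,z\partial_z\log\eps]$. Since $\log\eps=[\log N]_{>0}$, we obtain
\begin{equation}\label{eq:area}
\om^4x^2y^2F^\bullet=\Sigma,\qquad\text{where }\ \Sigma:=1-\CT N+\sum_{j\ge1}j\,\big([z^j]N\big)\big([z^j]\log N\big).
\end{equation}

\section{Asymptotic counting results}\label{sec:asympt}
We use singularity analysis~\cite[Chapter~VI]{FS}. Near a singularity $x_c>0$ we write
$$\eta=1-x/x_c,\qquad L=\log(1/\eta).$$
Suppose that a series is analytic at every point of the disc $|x|\le x_c$ except $x_c$. Suppose also that it extends to a neighborhood of $x_c$ in a sector $|\arg\eta|<\theta$ with $\theta>\pi/2$, where it is asymptotic to $K/(\eta L^j)$ for some $j\in\{0,2\}$. Then its $n$th coefficient is asymptotic to $Kx_c^{-n}/\log^jn$. For an even or odd series with singularities $\pm x_c$, the two contributions add up.

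We also use Pringsheim's theorem in the following form. If a power series has nonnegative coefficients and its sum extends analytically along $[0,r)$, then it converges for $|x|<r$.

\subsection{Two lemmas}
The following statements are proved in Section~\ref{sec:proofs}.

\begin{lem}\label{lem:log}
Let $Q_p(z,w)$ be a Laurent polynomial depending analytically on real parameters $p$ near $p_0$. Assume that $Q_p(e^{i\theta},e^{i\theta'})$ is nonnegative and vanishes only at $(z,w)=(1,1)$. Assume also that its quadratic part there is a form in $(\theta,\theta')$ of determinant $\delta^2$, with $\delta>0$. Then for any Laurent polynomial $\chi$ there are functions $A,B$, analytic near $(0,p_0)$, such that for small $m\ge0$,
$$\av{\chi\log(m+Q_p)}=A(m,p)+B(m,p)\,m\log m,\qquad B(0,p)=-\frac{\chi(1,1)}{4\pi\delta}.$$
\end{lem}

\begin{lem}\label{lem:invert}
Let $\Lambda(x,m)$ be real-analytic near $(x_c,0)$, with $\Lambda(x_c,0)=0$ and $\lambda:=\partial_x\Lambda(x_c,0)>0$. Suppose that $m(x)>0$ tends to $0$ as $x\uparrow x_c$ and satisfies $m\log m=\Lambda(x,m)$. Then $m$ extends analytically to small $\eta$ with $|\arg\eta|<\pi$. As $\eta\to0$ in this domain,
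$$m\sim\frac{\lambda x_c\eta}{L},\qquad \frac{dm}{dx}\to0,\qquad \frac{d^2m}{dx^2}\sim\frac{\lambda}{x_c\,\eta L^2},$$
and for some constant $c_1$,
$$m\log m\sim-\lambda x_c\eta,\qquad m\log^2m=\lambda x_c\eta\,\big(L+\log L+c_1+o(1)\big).$$
\end{lem}

\subsection{The number of polygons}\label{sec:polyasympt}
Fix $\om>0$ and set $y=x$. By uniqueness in Theorem~\ref{theo:exact}, we have $b'=b$. Let $s=z+z^{-1}$, $s'=w+w^{-1}$, and
$$\chi_0=1,\qquad\chi_1=4-s-s',\qquad\chi_2=(2-s)(2-s').$$
Then $P=m\chi_0+\beta\chi_1+\gamma\chi_2$, with $m=P(1,1)$, $\beta=b+2d$ and $\gamma=-d$. Write $p=(m,\beta,\gamma)$. The conditions~\eqref{eq:cond} become
\begin{equation}\label{eq:system}
\av{\chi_i\log P}=\rho_i(x)\quad(i=0,1,2),\qquad\text{where }\ \rho(x)=(0,\;4x,\;8x-4\om x^2).
\end{equation}
The Jacobian of this system with respect to $p$ is the matrix $M=(\av{\chi_i\chi_j/P})_{i,j}$. It is positive definite when $P>0$ on the torus. Equation~\eqref{eq:envelope} reads
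\begin{equation}\label{eq:aprime}
\frac{da}{dx}=4b+8\om xd=\beta\rho_1'+\gamma\rho_2'.
\end{equation}
Finally, let $P_\pm(z)=P(z,\pm1)=N(1\mp xZ)^2$, so that
\begin{equation}\label{eq:NZ}
N=\frac{\big(\sqrt{P_-}+\sqrt{P_+}\big)^2}4,\qquad xZ=\frac{\sqrt{P_-}-\sqrt{P_+}}{\sqrt{P_-}+\sqrt{P_+}}.
\end{equation}

\medskip\noindent\textbf{Step 1: the critical point.}
By the implicit function theorem, $p$ is analytic near $x=0$. Let $[0,x_c)$ be the maximal interval along which $p$ extends analytically with $P>0$ on the torus.

The series $xZ$ and $1-\eps$ have nonnegative coefficients. By~\eqref{eq:NZ} and the identity $N(1)=\eps(1)^2$, their values at $z=1$ extend analytically along $[0,x_c)$ and stay below $1$. As $xZ(1)\ge x$, we get $x_c\le1$. By Pringsheim's theorem, both series converge absolutely, and have modulus at most $1$, for $|x|\le x_c$ and $|z|=1$.

Hence $p$ is continuous on the closed disc $|x|\le x_c$, and~\eqref{eq:fact} holds there. Each factor of~\eqref{eq:fact} is of the form $1-h$, where $|h|\le1$ and $h$ is a power series without constant term in one of $z^{\pm1},w^{\pm1}$. So the Fourier coefficients of its logarithm are given by the formal expansion, and~\eqref{eq:system} also holds on the closed disc.

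Let $P_c$ be the value of $P$ at $x_c$. It is nonnegative and not identically zero. It must vanish somewhere on the torus, for otherwise $M$ would be invertible and $p$ would extend beyond $x_c$. By~\eqref{eq:fact}, we have $P_c\ge\eps(1)^2(1-x_cZ(1))^2=m(x_c)$. Hence $m(x_c)=0$.

We claim that $P_c(1,-1)=4\beta$ and $P_c(-1,-1)=8b$ are positive. If $\beta=0$, then $P_c=\gamma(2-s)(2-s')$ and $[zw]\log P_c=0$. If $b=0$, then $P_c(-z,-w)=P_c(z,w)$ and $[z]\log P_c=0$. Both conclusions contradict~\eqref{eq:cond}. As $P_c$ is affine in each of $s$ and $s'$, it follows that $P_c$ vanishes only at $(1,1)$, with quadratic part $\beta(\theta^2+\theta'^2)$. Since $4\beta=\eps(1)^2(1+x_cZ(1))^2$, we also get $\eps(1)>0$ and $x_cZ(1)=1$ at $x=x_c$. We write $\beta_c,\gamma_c$ for the values of $\beta,\gamma$ at $x_c$.

\medskip\noindent\textbf{Step 2: the value of $x_c$.}
Consider any polynomial $P=\beta\chi_1+\gamma\chi_2$ with $\beta>0$ and $k:=1+4\gamma/\beta>-1$. For $P_c$ the last inequality says that $b>0$. Let $z=e^{2it}$ and $\sigma=\sin t$, with $0\le t\le\pi/2$. Then $P_+=4\beta\sigma^2$ and $P_-=4\beta(1+k\sigma^2)$. As in~\eqref{eq:NZ}, the coefficient of $w$ in $-\log P$ is
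$$\varphi=\frac{\sqrt{1+k\sigma^2}-\sigma}{\sqrt{1+k\sigma^2}+\sigma}
=\frac{1+(k+1)\sigma^2-2\sigma\sqrt{1+k\sigma^2}}{D},\qquad D:=1+(k-1)\sigma^2.$$
For $k>0$ let $\vartheta=\arctan\sqrt k$. The substitution $\cos t=\sqrt{1+1/k}\,\sin v$ gives
$$\int_0^{\pi/2}\frac{\sigma\sqrt{1+k\sigma^2}}D\,dt=\frac{\pi/2-(1+k)\vartheta}{\sqrt k\,(1-k)},\qquad
\int_0^{\pi/2}\sigma\sqrt{1+k\sigma^2}\,dt=\frac12+\frac{(1+k)\vartheta}{2\sqrt k}.$$
Moreover $\av{1/D}=1/\sqrt k$ and $\cos2t=1-2(D-1)/(k-1)$. These identities yield
\begin{equation}\label{eq:coefXY}
-[w]\log P=\av\varphi=X(k),\qquad-[zw]\log P=\av{\varphi\cos2t}=Y(k),
\end{equation}
with $X,Y$ as in~\eqref{eq:XY}. By analyticity, \eqref{eq:coefXY} holds for all $k>-1$.

The function $\varphi$ is increasing and concave in $k$. Hence $X'>0$ and $X$ is concave. Since $X(1)=1-2/\pi$, the function $Y$ is twice the slope of a chord of $X$, so $Y>0$ and $Y'\le0$. Thus $Y/X^2$ decreases strictly, from $+\infty$ at $k=-1$ to $0$ at $k=\infty$. The equation $Y=\om X^2$ therefore has a unique solution, and $\tau>0$. Applying~\eqref{eq:coefXY} to $P_c$ shows that $x_c=X(k)=1/\mu$ for this solution. The condition $\av{\log P_c}=0$ gives
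$$\beta_c=\exp\Big(-\av{\log\big(\chi_1+\tfrac{k-1}4\chi_2\big)}\Big).$$

\medskip\noindent\textbf{Step 3: the rest of the circle.}
On $[0,x_c)$ the polynomial $P$ is bounded above, so $M$ is bounded below by a fixed positive definite matrix. Hence $\partial_xp$ is bounded there, and by~\eqref{eq:aprime} so is $d^2a/dx^2$. By~\eqref{eq:F} and Pringsheim's theorem, the coefficients $F_n=[x^n]F(x,x,\om)$ satisfy $\sum n^2F_nx_c^n<\infty$.

A polygon of perimeter $n$ has at most $n$ reflex vertices. So all the derivatives of $F$ of order at most $2$ in $(x,\om)$ are bounded in the disc $|x|<x_c$. By~\eqref{eq:F}, \eqref{eq:d} and~\eqref{eq:aprime}, the vectors $\partial_xp$ and $\partial_\om p$ are bounded in this disc as well.

Now let $|x_1|=x_c$ with $x_1\ne\pm x_c$. The series $Z$ contains the terms $1$, $\om xz$ and $\om x/z$, so $|x_1Z|<1$ for $|z|=1$. Also $|1-\eps|<1$ by Step~1. Hence $P$ does not vanish on the torus at $x_1$, and $M$ is continuous at $x_1$. For $|x|<x_c$ we have
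$$M\,\partial_xp=(0,4,8-8\om x),\qquad M\,\partial_\om p=(0,0,-4x^2),\qquad Mp=(1,4,4).$$
The determinant of the three right-hand sides is $\pm16x^2$, and the three vectors to which $M$ is applied are bounded. Therefore $\det M\neq0$ at $x_1$. By the implicit function theorem, $p$ is analytic at $x_1$, and so is $F$.

\medskip\noindent\textbf{Step 4: the singular behavior.}
We apply Lemma~\ref{lem:log} to $Q=\beta\chi_1+\gamma\chi_2$. Since $\chi_1$ and $\chi_2$ vanish at $(1,1)$, the system~\eqref{eq:system} takes the form
$$A_0+B_0\,\Lambda=0,\qquad A_i+B_i\,m\Lambda=\rho_i(x)\quad(i=1,2),\qquad\text{with }\ \Lambda=m\log m.$$
Here $A_i,B_i$ are analytic in $p$ near $(0,\beta_c,\gamma_c)$, and $B_0=-1/(4\pi\beta_c)$ at this point.

Let $K=(\av{\chi_i\chi_j/P_c})_{i,j\in\{1,2\}}$, which is positive definite, and let $\xi=(\av{\chi_i/P_c})_{i\in\{1,2\}}$. At the critical point,
$$\partial_{(\beta,\gamma)}(A_1,A_2)=K,\qquad\partial_m(A_1,A_2)=\partial_{(\beta,\gamma)}A_0=\xi.$$
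Regard $\Lambda$ as an independent unknown. By the implicit function theorem, $\Lambda,\beta,\gamma$ are analytic functions of $(x,m)$ near $(x_c,0)$. At this point, with $\rho'=(\rho_1',\rho_2')$,
$$\partial_x(\beta,\gamma)=K^{-1}\rho',\qquad\partial_m(\beta,\gamma)=-K^{-1}\xi,\qquad\partial_x\Lambda=4\pi\beta_c\;\xi^TK^{-1}\rho'.$$

Let us show that $\xi^TK^{-1}\rho'=\tau$. Restrict the functions $\beta,\gamma$ to $m=0$, and let $\psi(x)=\av{\log(\beta\chi_1+\gamma\chi_2)}$. Then $\psi(x_c)=0$ and $\psi'(x_c)=\xi^TK^{-1}\rho'$. Let $k(x)=1+4\gamma/\beta$. By~\eqref{eq:coefXY}, the last two equations of the system read $4\psi+4X=4x$ and $4\psi+8X-4Y=8x-4\om x^2$. That is,
$$X(k(x))=x-\psi(x),\qquad Y(k(x))=\om x^2-\psi(x).$$
Differentiating at $x_c$ and eliminating $k'(x_c)$ gives $\psi'(x_c)=\tau$.

Thus Lemma~\ref{lem:invert} applies to $m(x)$, with $\lambda=4\pi\beta_c\tau$. By~\eqref{eq:aprime}, $da/dx$ is an analytic function of $(x,m)$, whose derivative in $m$ at $(x_c,0)$ is $-\rho'^TK^{-1}\xi=-\tau$. Hence
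$$\frac{d^3a}{dx^3}\sim-\frac{\lambda\tau}{x_c\,\eta L^2}.$$
The series $a$ is even. By Step~3 and singularity analysis, for $n$ even,
\begin{equation}\label{eq:an}
-[x^n]a\sim\frac{2\lambda\tau\,\mu^{n-2}}{n^3\log^2n}.
\end{equation}
By~\eqref{eq:F}, this proves the first estimate of Theorem~\ref{theo:asympt}, with
$$C=8\pi\beta_c\,\tau^2\mu^2\om^{-4}.$$

\subsection{The mean area}
Through~\eqref{eq:NZ}, the quantity $\Sigma$ of~\eqref{eq:area} is a function of $p=(m,\beta,\gamma)$. The next lemma is also proved in Section~\ref{sec:proofs}.

\begin{lem}\label{lem:area}
The function $\Sigma$ extends analytically to $(\beta,\gamma)$ near $(\beta_c,\gamma_c)$ and small $m$ with $|\arg m|<3\pi/4$. In this domain,
$$\Sigma=\Sigma_0(\beta,\gamma)-\frac{m\log^2m}{8\pi^2}+\Sigma_1(\beta,\gamma)\,m\log m+O(m),$$
where $\Sigma_0$ is analytic and $\Sigma_1$ is continuous.
\end{lem}

The function $\log N$ is the average of $\log P$ over $w$. By Step~3, $\Sigma$ is therefore an analytic function of $x$ at every point of the closed disc except $\pm x_c$.

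Near $x_c$, the functions $\beta$ and $\gamma$ are analytic in $(x,m)$, and $m=o(\eta)$. Lemmas~\ref{lem:invert} and~\ref{lem:area} then give, for $|\arg\eta|\le2\pi/3$ and some constants $c_2,c_3$,
$$\Sigma=c_2+c_3\eta-\frac{\lambda x_c}{8\pi^2}\,\eta\,(L+\log L)+o(\eta).$$
By Cauchy's estimates, $d^2\Sigma/dx^2\sim\lambda/(8\pi^2x_c\eta)$ in a slightly smaller sector. Since $\Sigma$ is even, we get for $n$ even
$$[x^n]\Sigma\sim\frac{\lambda\,\mu^{n-1}}{4\pi^2n^2}.$$
By~\eqref{eq:F} and~\eqref{eq:area}, the mean area in perimeter $n-4$ is $-[x^n]\Sigma/[x^n]a$. Dividing by~\eqref{eq:an} completes the proof of Theorem~\ref{theo:asympt}.

\subsection{Flat maps with arbitrary angles}
We now prove the estimate in Theorem~\ref{theo:free}. Let $x_c=1/\mu_q$. For $0<x<x_c$, the equation $\av{\log(c-xA_q)}=0$ has a unique solution $c>qx$. It is analytic in $x$, it agrees with the series $c(x)$ near $0$, and $m:=c-qx$ tends to $0$ as $x\uparrow x_c$.

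At $z=1$, the quadratic equation~\eqref{eq:V} has positive discriminant as long as $m>0$. So $S(1)=\sqrt{V(1)}$ extends analytically along $[0,x_c)$, and $xJ(1)V(1)<1$ there. The series $S$ and $1-1/S$ have nonnegative coefficients. Hence they converge absolutely for $|x|\le x_c$ and $|z|=1$, with $|1-1/S|<1$ and $|xJV|\le1$.

The series $V$ contains the terms $1$, $xz$ and $x/z$, and also $x^2z$ when $q=6$. Thus $|xJV|<1$ unless $x=x_c$, or $q=4$ and $x=-x_c$. At any other point of the closed disc, \eqref{eq:factfree} shows that $c-xA_q$ does not vanish on the torus. Its values form a segment, which then lies in an open half-plane bounded by a line through $0$. Hence $\av{1/(c-xA_q)}\ne0$, and $c$ is analytic at this point by the implicit function theorem.

Near $x_c$ we apply Lemma~\ref{lem:log} to $Q=x(q-A_q)$. Here $\delta=x\delta_q$, with $\delta_4=1$ and $\delta_6=\sqrt3$. Since $\av{\log Q}=\log(x/x_c)$, the hypotheses of Lemma~\ref{lem:invert} hold with $\lambda=4\pi\delta_q$. Therefore $d^2c/dx^2\sim4\pi\delta_q/(x_c\eta L^2)$, and
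$$[x^n]c\sim e_q\,\frac{4\pi\delta_q\,\mu_q^{\,n-1}}{n^2\log^2n},$$
where $e_6=1$, and $e_4=2$ with $n$ even. By~\eqref{eq:c} we have $r_n\sim[x^n]c/q$, which completes the proof.

\section{Proofs of the analytic lemmas}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:log}}
By the Morse lemma with parameters, there are local coordinates near $(1,1)$, analytic in $p$, in which $Q_p$ is the squared distance to the origin. Fix a small $t_0>0$. The region $Q_p\ge t_0$ contributes an analytic function of $(m,p)$. In polar coordinates, the region $Q_p\le t_0$ contributes
$$\int_0^{t_0}h(t,p)\log(m+t)\,dt,$$
where $h$ is analytic and $h(0,p)=\chi(1,1)/(4\pi\delta)$. We integrate by parts, using the primitive $H(t)=\int_{-m}^th$. Since $H(t)/(m+t)$ is analytic, the only non-analytic term is $-H(0)\log m$. Finally, $H(0)/m$ is analytic and equals $h(0,p)$ at $m=0$. \qed

\subsection{Proof of Lemma~\ref{lem:invert}}
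With $c_0=\partial_m\Lambda(x_c,0)$, the equation reads
\begin{equation}\label{eq:mlogm}
m\log m=-\lambda x_c\eta+c_0m+O(|\eta|^2+|m|^2).
\end{equation}
Put $m=\lambda x_c\eta v/L$, so that $\log m=-L-\log L+\log(\lambda x_cv)$. Then~\eqref{eq:mlogm} becomes $v=1+R(\eta,v)$. The function $R$ is analytic, and it is $O(\log|L|/|L|)$ uniformly for $|v-1|\le1/2$ and $|\arg\eta|<\pi$. By Rouch\'e's theorem, there is a unique solution $v(\eta)$ in this disc. It is analytic and tends to $1$. For $\eta>0$ it gives the function $m(x)$, because~\eqref{eq:mlogm} forces $m(x)\sim\lambda x_c\eta/L$.

The estimates for $m\log m$ and $m\log^2m$ follow from~\eqref{eq:mlogm} and from the expression of $\log m$. Differentiating the equation in $x$ gives $m'(\log m+1-\partial_m\Lambda)=\partial_x\Lambda$, so $m'\sim-\lambda/L$. Differentiating again gives $m''(\log m+1-\partial_m\Lambda)=-m'^2/m+O(1)$, so $m''\sim\lambda/(x_c\eta L^2)$. \qed

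\subsection{Proof of Lemma~\ref{lem:area}}
Write $z=e^{-\zeta}$. Then $P_+=m+\beta(2-2\cosh\zeta)$ vanishes at $\zeta=\pm v$, where $\nu:=v^2=m/\beta+O(m^2)$ is analytic in $p$. The function $P_-$ does not vanish near the unit circle. By~\eqref{eq:NZ}, near $\zeta=0$,
$$N=\text{analytic}+\tfrac12\sqrt{P_+P_-},\qquad\log N=\text{analytic}+2\operatorname{artanh}\sqrt{P_+/P_-}.$$
The two singular terms can be written $\sqrt{\nu-\zeta^2}\,g_1(\zeta)$ and $\sqrt{\nu-\zeta^2}\,g_2(\zeta)$. The functions $g_1,g_2$ are analytic in $(\zeta,p)$, and $g_1(0)g_2(0)=\beta+O(m)$.

Fix a small $\zeta_0>0$. In the Fourier integral for $[z^j]N=[z^{-j}]N$, we move the contour from $\operatorname{Re}\zeta=0$ to $\operatorname{Re}\zeta=\zeta_0$. For $j\ge0$ this gives
$$[z^j]N=-\frac1\pi\int_v^{\zeta_0}\sqrt{\zeta^2-\nu}\;g_1(\zeta)\,e^{-j\zeta}\,d\zeta+\frac1{2\pi i}\int_{\zeta_0-i\pi}^{\zeta_0+i\pi}N\,e^{-j\zeta}\,d\zeta,$$
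and the same formula holds for $\log N$, with $g_2$ in place of $g_1$. The second integrand is analytic in $p$. The first integral, which we call a \emph{cut integral}, is taken along the segment from $v$ to $\zeta_0$. These formulas extend to $|\arg m|<3\pi/4$, where $v$ stays in a sector of half-angle smaller than $\pi/2$. On the segment we then have $|\zeta+\zeta'|\ge\mathrm{const}\,(|\zeta|+|\zeta'|)$.

We substitute these expressions in~\eqref{eq:area} and use $\sum_jje^{-j(\zeta+\zeta')}=1/(4\sinh^2\frac{\zeta+\zeta'}2)$. In what follows we treat $\nu$ as a variable independent of the parameters $p$ appearing in the analytic factors. All the estimates are uniform in $p$.

The terms with no cut integral are analytic. The terms with one cut integral have the form $\int_v^{\zeta_0}\sqrt{\zeta^2-\nu}\,h(\zeta)\,d\zeta$ with $h$ analytic. Their derivative in $\nu$ is $\frac14h(0)\log\nu+O(1)$. So they equal their value at $\nu=0$, plus a multiple of $\nu\log\nu$, plus $O(\nu)$.

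The remaining term is $I/\pi^2$, where
$$I=\int_v^{\zeta_0}\!\!\int_v^{\zeta_0}\frac{\sqrt{\zeta^2-\nu}\,\sqrt{\zeta'^2-\nu}}{(\zeta+\zeta')^2}\;g(\zeta,\zeta')\,d\zeta\,d\zeta'.$$
Here $g$ is analytic and $g_0:=g(0,0)=\beta+O(m)$. We have $\partial_\nu I=-\frac12(I_1+I_2)$, where
$$I_1=\int_v^{\zeta_0}\frac{H(\zeta)\,d\zeta}{\sqrt{\zeta^2-\nu}},\qquad H(\zeta)=\int_v^{\zeta_0}\frac{\sqrt{\zeta'^2-\nu}}{(\zeta+\zeta')^2}\,g(\zeta,\zeta')\,d\zeta',$$
and $I_2$ is the same expression with the two arguments of $g$ exchanged.

In $H$, replacing $\sqrt{\zeta'^2-\nu}$ by $\zeta'$ and the lower limit by $0$ changes the value by $O(|v/\zeta|)$. Since $g=g_0+O(|\zeta|+|\zeta'|)$, we obtain
$$H(\zeta)=g_0\log(1/\zeta)+h_0+O\big(|\zeta|^{1/2}+|v/\zeta|\big),$$
with $h_0$ depending only on $g$. The error term contributes $O(1)$ to $I_1$. In the main term, replacing $1/\sqrt{\zeta^2-\nu}$ by $1/\zeta$ changes $I_1$ by $g_0\log2\cdot\log(1/v)+O(1)$, as one sees by scaling $\zeta$ by $v$. Hence $I_1$ and $I_2$ are both of the form $\frac{g_0}2\log^2v+\mathrm{const}\cdot\log v+O(1)$. Integrating in $\nu$,
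$$I=I|_{\nu=0}-\frac{g_0}8\,\nu\log^2\nu+\mathrm{const}\cdot\nu\log\nu+O(\nu).$$
All the values at $\nu=0$, and all the coefficients of $\nu\log\nu$, are analytic in $p$. Since $g_0\nu=m+O(m^2)$, the lemma follows. \qed

\section{Concluding remarks}\label{sec:remarks}
Theorem~\ref{theo:asympt} can be compared with the enumeration of rigid quadrangulations. As $\om\to0$ we have $k\to\infty$, $X(k)=1-2/\sqrt k+O(1/k)$ and $Y(k)\sim4/(\pi k)$. Hence
$$\frac{\om}{4(1-x_c)^2}\longrightarrow\frac1{4\pi}.$$
Heuristically, the polygons in this limit are generic. Each reflex vertex brings two free lengths, and each free length has total weight about $1/(2(1-x))$. So the limit above agrees with the growth rate $4\pi$ found in~\cite{Bu,BMEP}.

Our proofs are not bijective. It would be interesting to explain combinatorially why~\eqref{eq:rn} involves closed walks, and why flat maps grow at the same rate as spanning trees.

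The results also have clear limits. We treat a single boundary, whereas the formulas of~\cite{BF,Kri} allow any number of them; with several boundaries the rows no longer form a tree. We obtain the mean area but not its distribution, because a weight on the area destroys the symmetry used in Proposition~\ref{prop:fact}. Lastly, the method uses that seams are paths, so it does not apply to internal vertices of degree larger than $q$. That case corresponds to Jackiw--Teitelboim gravity in negative curvature, and we leave it open.

\end{document}
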